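# Sparse Dirichlet series, a positive sum rule and Riemann's functional equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the 1950s Bochner, Chandrasekharan, Mandelbrojt and Kahane studied general Dirichlet series satisfying Riemann's functional equation with a parameter $\delta$. For odd integers $\delta$, under separation conditions on the exponents, only $\delta=1$ and $\delta=3$ were found to occur.

We prove this for all real $\delta$, allowing the gaps between exponents of size $x$ to be as small as $x^{-\theta}$ for any $\theta<1$. For $\theta=1$ every $\delta>0$ occurs. More generally, we determine all functional equations with gamma factors that have a sparse solution. Up to a change of variable they are the two equations of Dirichlet $L$-functions. The main tool is a sum rule in which a positive series is multiplied by the Stirling coefficients of the gamma factor.

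**Contents.** 0. Introduction. 1. Functional equations as summation formulas. 2. Exponents with large gaps. 3. Exponents of bounded density. 4. Applications.

## 0 Introduction

**A. Riemann's equation with a parameter.** Hamburger [H] characterized $\zeta(s)$ among ordinary Dirichlet series by its functional equation. Bochner and Chandrasekharan [BC] extended the question to general Dirichlet series $\varphi(s)=\sum a_nx_n^{-s}$, $\psi(s)=\sum b_ny_n^{-s}$ and to the equation

$$\pi^{-s/2}\,\Gamma\Big(\frac s2\Big)\varphi(s)=\pi^{-(\delta-s)/2}\,\Gamma\Big(\frac{\delta-s}2\Big)\psi(\delta-s).\tag{0.1}$$

This is Hecke's equation of weight $\delta/2$. For a positive integer $\delta$ it expresses a radial summation formula in $\mathbb R^\delta$.

If the exponents may be as dense as $\sqrt n$, every $\delta>0$ occurs. Chandrasekharan and Mandelbrojt [CM1, CM2] and Kahane and Mandelbrojt [KM] considered exponents which are separated or have bounded density; see [Bu] for an account. For odd $\delta$ the equation reduces to a Fourier summation formula, and under conditions of this kind only $\delta=1,3$ survive. There is no such reduction for other $\delta$. As far as we know, the set of admissible $\delta$ has remained undetermined. We determine it in this paper.

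**B. Other gamma factors.** The same question can be asked for any product of gamma functions, of degree $d$ in the sense of Selberg. For *ordinary* Dirichlet series the range $d<2$ is understood. There are no solutions for $0<d<1$, see [CG, KP1]. Only the equations of Dirichlet $L$-functions occur for $d=1$, see [KP1], and there are no solutions for $1<d<2$, see [KP2, KP4]. For $d\ge1$ the proofs depend on the exponents being integers. If arbitrary exponents are allowed, every gamma factor occurs [KP3].

For the Fourier transform, Kulikov, Nazarov and Sodin [KNS, §2.3] found a critical spacing of the nodes. Denser nodes carry an infinite-dimensional space of summation formulas, and sparser nodes carry a finite-dimensional one. We work on the sparse side of this threshold and ask for which gamma factors there is any solution at all.

**C. A sum rule.** The mechanism is easiest to describe, informally, for (0.1). After normalizing the coefficients, the equation writes the measure $\mu=\sum a_n\delta_{x_n}$ as a superposition of Bessel waves $b_n\sqrt{y_nx}\,J_\nu(y_nx)$, where $\nu=\delta/2-1$. The squared amplitude of $\sqrt zJ_\nu(z)$ is proportional to

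$$1+\frac{(\delta-1)(\delta-3)}{8z^2}+\cdots .$$

Consider $\overline{\mu(x)}\,\mu(x+h)$ for a very small $h\ne0$. It vanishes because the $x_n$ are far apart. On averaging it over large $x$, the products of different waves disappear because the $y_n$ are far apart. The coefficient of $x^{-2}$ in what remains gives

$$(\delta-1)(\delta-3)\sum_n|b_n|^2y_n^{-2}=0 .$$

The precise and general form of this identity is Proposition 2.2.3.

**D. The main points of the paper.** Call a solution *sparse* if its exponents have gaps $\gg x_n^{-\theta}$ and $\gg y_n^{-\theta'}$ with $\theta\theta'<1$, or if one of the two sequences has bounded density.

1. Equation (0.1) has a sparse solution if and only if $\delta=1$ or $\delta=3$. The condition $\theta\theta'<1$ cannot be relaxed to $\theta\theta'\le1$.
2. A functional equation with an arbitrary gamma factor has a sparse solution if and only if it is a rescaled equation of a Dirichlet $L$-function (Theorem 1.1.4). This classifies the equations of degree $1\le d<2$ which are solvable with separated exponents.
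3. In $\mathbb R^n$, $n\ne1,3$, there is no summation formula carried by sparse families of concentric spheres.
4. A holomorphic series with gaps $\gg\lambda_n^\varepsilon$ between its exponents $\lambda_n$ can be automorphic only in weight $1/2$ or $3/2$. No arithmeticity of the group is needed. For congruence groups compare Vignéras [V].

**E. Origin of the method.** Multiplying a measure by its own translate in order to exploit a gap in the spectrum is the device of Lev and Olevskii [LO]. The resulting series $\sum|b_n|^2y_n^{-m}$ is of Rankin–Selberg type, and such series were applied to the degree problem in [KP2]. The expansion of the kernel in §1.2 is classical, cf. [CN]. The use of almost periodicity in Chapter 3 goes back to [CM1, KM]. The proofs below use no theorem from these papers.

**F. Possible further directions.** We classify the equations and do not describe their solutions. For $\delta=1$ and separated exponents on both sides the solutions are described in [LO], while [KS] gives nonperiodic ones with one side separated.

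One may ask whether the gap condition can be replaced by the bound $O(R^{2-\varepsilon})$ for the number of exponents below $R$. The bound $o(R^2)$ is not enough, as sums of two squares show.

**G. Organization of the paper.** Chapter 1 states the main theorem and translates the functional equation into a summation formula. Chapters 2 and 3 treat the two kinds of sparsity. Chapter 4 contains the applications.

**H. Notations and conventions.** For a meromorphic function $f$ we write $\bar f(s)=\overline{f(\bar s)}$, and similarly for formal series. We put $(s)_j=s(s+1)\cdots(s+j-1)$. The symbol $\int_{(c)}$ denotes integration over the line $\operatorname{Re}s=c$. A *power-log sum* is a finite linear combination of the functions $x^\alpha\log^kx$ on $(0,\infty)$, with $\alpha\in\mathbb C$, $k\in\mathbb Z_{\ge 0}$. For such a sum $f$ we denote by $[x^\alpha]f$ the coefficient of $x^\alpha\log^0x$.

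## 1 Functional equations as summation formulas

### 1.1 Sparse solutions: statement of results

**A. Solutions.** Let

$$\gamma(s)=Q^s\prod_{j=1}^r\Gamma(\alpha_js+\beta_j),\qquad r\ge1,\quad Q,\alpha_j>0,\quad\beta_j\in\mathbb C,$$

and let $d=2\sum\alpha_j$ be its degree. We consider the equation

$$F(s)=\chi(s)\,G(1-s),\qquad \chi(s)=\bar\gamma(1-s)/\gamma(s).\tag{1.1.1}$$

**Definition 1.1.2.** A *solution* is a pair of nonzero Dirichlet series $F(s)=\sum a_n\lambda_n^{-s}$, $G(s)=\sum b_n\lambda_n'^{\,-s}$ with the following properties.

- The exponents are positive and strictly increasing, without finite accumulation points. All the coefficients are nonzero.
- Both series converge absolutely for large $\operatorname{Re}s$.
- They extend meromorphically to $\mathbb C$, with finitely many poles and polynomial growth in vertical strips, and satisfy (1.1.1).

The position of the poles is not restricted. A root number can be absorbed into $G$.

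**Definition 1.1.3.** Put $x_n=\lambda_n^{1/d}$, $y_n=\lambda_n'^{\,1/d}$. A solution is *sparse* if one of the following holds.

**(G)** There are $\theta,\theta'\ge0$ with $\theta\theta'<1$ such that $x_{n+1}-x_n\gg x_n^{-\theta}$ and $y_{n+1}-y_n\gg y_n^{-\theta'}$.

**(B)** One of the sequences $(x_n)$, $(y_n)$ has a bounded number of terms in intervals of length $1$.

**Theorem 1.1.4.** *Equation (1.1.1) has a sparse solution if and only if*

$$\chi(s)=c\,q^s\,\frac{\Gamma\big(\frac d2(1-s)+\bar\beta\big)}{\Gamma\big(\frac d2s+\beta\big)},\qquad \operatorname{Re}\beta\in\Big\{\frac{1-d}4,\ \frac{3-d}4\Big\},$$

*for some $c\neq 0$, $q>0$ and $\beta$.*

**B. Reduction to degree 1.** For real $\tau$, the substitution $s\mapsto\frac12+\frac1d(s-\frac12)+i\tau$ preserves the form of (1.1.1). It makes the degree equal to $1$ and the exponents equal to $x_n,y_n$. Choosing $\tau$ suitably, we assume from now on that

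$$\sum\alpha_j=\tfrac12,\qquad \sum\operatorname{Im}\beta_j=0,\qquad F(s)=\sum a_nx_n^{-s},\quad G(s)=\sum b_ny_n^{-s}.$$

We can change $Q$ at will by rescaling the $y_n$ and $b_n$. Interchanging $F$ and $G$ replaces $\gamma$ by $\bar\gamma$, so in case (B) we assume that $(x_n)$ has bounded density.

The condition of the theorem now becomes

$$\chi(s)=c\,q^s\,\Gamma\Big(\frac{1-s+\mathfrak a}2\Big)\Big/\Gamma\Big(\frac{s+\mathfrak a}2\Big),\qquad \mathfrak a\in\{0,1\}.\tag{1.1.5}$$

These equations are solved, after rescaling, by $\zeta(s)$ and by the $L$-function of the odd character modulo $4$. This proves the "if" part.

### 1.2 The Stirling series and the kernel

**A. Factorization of $\chi$.** By the reflection formula, $\chi(s)=Q^{1-2s}\pi^{-r}\,Y(s)\prod_j\sin\pi(\alpha_js+\beta_j)$, where

$$Y(s)=\prod_j\Gamma\big(\alpha_j(1-s)+\bar\beta_j\big)\,\Gamma(1-\alpha_js-\beta_j).$$

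Put $z=1-s$. By our normalization, Stirling's expansion of $\log Y$ begins with $(z-\frac12)\log z$ plus a linear function of $z$ with real slope. So for a suitable $Q$ we have

$$\chi(s)=\Gamma(1-s)\,S(s)\,E(s).\tag{1.2.1}$$

Here $S$ is a constant multiple of the product of sines, and $E$ is a constant multiple of $C^z\,Y(s)/\Gamma(1-s)$ for some $C>0$. In every sector $|\arg z|\le\pi-\varepsilon$ the function $E$ has an asymptotic expansion

$$E(s)\sim\sum_{j\ge0}\frac{c_j}{(s)_j},\qquad c_0=1 .$$

We call it the *Stirling series* and denote it by $\mathsf E(s)\in\mathbb C[[1/s]]$. Multiplying out the sines, we write

$$S(s)=\sum_\zeta\omega_\zeta\,\zeta^{1-s},\qquad \zeta=e^{i\vartheta},\quad|\vartheta|\le\pi/2,\quad \zeta^{1-s}:=e^{i\vartheta(1-s)}.$$

The sum is finite, and $\omega_{i},\omega_{-i}\ne0$.

We have $\chi(s)\bar\chi(1-s)=1$. As $\operatorname{Im}s\to+\infty$ in a vertical strip, the product $\Gamma(1-s)\Gamma(s)S(s)\bar S(1-s)$ is constant up to an exponentially small error. Therefore

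$$\mathsf E(s)\,\bar{\mathsf E}(1-s)=1 .\tag{1.2.2}$$

**B. The summation formula.** Fix a solution and introduce

$$\mu=\sum a_n\delta_{x_n},\qquad P(x)=\sum\operatorname{Res}_sF(s)x^{s-1}.$$

Thus $P$ is a power-log sum. Put $\Xi=\{\pm y_n\}$ and $b_{\pm y_n}=\omega_{\pm i}\,b_n$. The series

$$u_j(x)=\sum_{\xi\in\Xi}b_\xi\,(i\xi)^{-j}e^{i\xi x},\qquad j\ge0,$$

converge to distributions on $\mathbb R$. We have $u_{j+1}'=u_j$, and $u_j$ is continuous for large $j$.

**Proposition 1.2.3.** *For every $A>0$ and all sufficiently large $N$ we have, on $(1,\infty)$,*

$$\mu=P+\sum_{j<N}c_jx^{-j}u_j+\rho_N,$$

*where $\rho_N$ is a continuous function and $\rho_N(x)=O(x^{-A})$.*

*Proof:* Let $f\in C_c^\infty(0,\infty)$ and $\tilde f(s)=\int f(x)x^{s-1}dx$. Mellin inversion and a shift of the contour give, for large $\sigma$,

$$\langle\mu-P,f\rangle=\frac1{2\pi i}\int_{(-\sigma)}\tilde f(s)\chi(s)G(1-s)\,ds.\tag{1.2.4}$$

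For $y>0$, $c<1$ and $|\arg\zeta|\le\pi/2$ we have

$$\int f(x)e^{-\bar\zeta yx}dx=\frac1{2\pi i}\int_{(c)}\tilde f(s)\Gamma(1-s)\zeta^{1-s}y^{s-1}ds.\tag{1.2.5}$$

The endpoint cases $\zeta=\pm i$ follow by continuity, since $\tilde f$ decays rapidly. Apply this to $x^{-j}f$ and use $\Gamma(1-s)=(-1)^j(s)_j\Gamma(1-s-j)$. For $c<1-j$ we get

$$\int f(x)(\pm iyx)^{-j}e^{\pm iyx}dx=\frac1{2\pi i}\int_{(c)}\tilde f(s)\frac{\Gamma(1-s)}{(s)_j}(\pm i)^{1-s}y^{s-1}ds .$$

Take a large non-integer $\sigma>A$ and $N\ge\sigma+3$. On the line $\operatorname{Re}s=-\sigma$,

$$\chi(s)=\sum_{j<N}\sum_\pm c_j\,\omega_{\pm i}\,(\pm i)^{1-s}\frac{\Gamma(1-s)}{(s)_j}+O\big((1+|s|)^{-2}\big).$$

Substitute this into (1.2.4). The error term contributes a continuous function of size $O(x^{-\sigma-1})$. In the $j$th main term, expand $G$ and move the contour to the left of $1-j$ if necessary. The finitely many poles crossed have $\operatorname{Re}s<-\sigma$, so they also contribute $O(x^{-\sigma-1})$ for $x\geq1$. What remains is $\langle c_jx^{-j}u_j,f\rangle$. ∎

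**C. The case of a trivial Stirling series.**

**Proposition 1.2.6.** *Suppose that $\mathsf E=1$. Then $E\equiv1$, all zeros of $S$ are integers, and $\omega_{\bar\zeta}=\overline{\omega_\zeta}$. On $(0,\infty)$ we have*

$$\mu=P+\sum_\zeta\omega_\zeta\sum_nb_ne^{-\bar\zeta y_nx}.\tag{1.2.7}$$

*Proof:* For large real $z$,

$$\frac{d^2}{dz^2}\log\Gamma(\alpha z+\beta)=\int_0^\infty\frac{u\,e^{-\beta u/\alpha}}{1-e^{-u/\alpha}}\,e^{-zu}\,du .$$

So $(\log E)''$ is the Laplace transform of a function analytic on $[0,\infty)$. Since $\mathsf E=1$, Watson's lemma shows that the Taylor series of this function at $0$ vanishes. Hence $(\log E)''=0$ and $E\equiv1$.

It follows that the poles of $Y$ are exactly the positive integers. In particular $(1+l-\beta_j)/\alpha_j\in\mathbb Z$ for all $l\ge0$, and therefore for all $l\in\mathbb Z$. So the zeros of $S$ are integers and the $\beta_j$ are real. Then $\chi$ and $S$ are real on the real axis, which gives $\omega_{\bar\zeta}=\overline{\omega_\zeta}$. Finally, (1.2.7) follows from (1.2.4) and (1.2.5). ∎

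**D. Plan of the proof.** We deduce the "only if" part of Theorem 1.1.4 from the next two propositions.

**Proposition 1.2.8.** *If a sparse solution exists, then $\mathsf E=1$.*

**Proposition 1.2.9.** *If a sparse solution exists and $\mathsf E=1$, then $\omega_\zeta=0$ for $\zeta\ne\pm i$.*

Indeed, they show that $S$ is a linear combination of $e^{\pm i\pi s/2}$ with a zero at an integer. So $\chi(s)$ is a constant multiple of $\Gamma(1-s)\sin\frac\pi2(s+\mathfrak a)$ with $\mathfrak a\in\{0,1\}$. By the duplication and reflection formulas this is (1.1.5).

**Example 1.2.10.** The second proposition is needed. The factor $\gamma(s)=\Gamma(\frac{s+2}4)\Gamma(\frac{s+3}4)$ has $\mathsf E=1$, but its kernel contains a term $e^{-yx}$ besides $e^{\pm iyx}$.

## 2 Exponents with large gaps

In this chapter we assume (G). Fix $\eta>\theta$ with $\eta\theta'<1$. We let $X\to\infty$ and put $T=X^\eta$. We fix $B$ such that $\sum|a_n|x_n^{-B}$ and $\sum|b_n|y_n^{-B}$ converge and $P(x)=O(x^B)$ at infinity.

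### 2.1 Passing to the diagonal

**A. Off-diagonal frequencies.** Put $b_0=1$. For distinct $\xi,\xi'\in\Xi\cup\{0\}$ put

$$\Pi(\xi,\xi')=(1+X|\xi-\xi'|)(1+|\xi'|/T).$$

**Lemma 2.1.1.** *For every $A$ there is $L$ such that*

$$\sum_{\xi\ne\xi'}|b_\xi b_{\xi'}|\,(1+|\xi|+|\xi'|)^A\,\Pi(\xi,\xi')^{-L}\ll X^{-A}.$$

*Proof:* We have $1+|\xi'|\le T\Pi$. So (G) gives $\Pi\ge X|\xi-\xi'|\gg X(T\Pi)^{-\theta'}$, that is, $X^{1-\eta\theta'}\ll\Pi^{1+\theta'}$. Hence $X$ and $T$ are bounded by a fixed power of $\Pi$, and then so are $|\xi'|$ and $|\xi|$. ∎

**B. The basic identity.** For $l\ge0$ define the polynomials

$$Q_l(z)=\sum_{j+j'+k=l}(-1)^{j'}c_j\bar c_{j'}\binom{-j}{k}z^k,\qquad p_l(h)=\sum_{k\ge0}[x^{-l}]\big(\overline{P}\,P^{(k)}\big)\,\frac{h^k}{k!}.$$

The second sum is finite because differentiation lowers the exponents in $P$.

**Proposition 2.1.2.** *Let $\phi\in C_c^\infty(\mathbb R)$ and $\phi(0)=0$. For every $l\geq 0$ and every $A$, as $T\to\infty$,*

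$$\int T\phi(Th)\,p_l(h)\,dh+\sum_{\xi\in\Xi}|b_\xi|^2(i\xi)^{-l}\int T\phi(Th)\,Q_l(i\xi h)\,e^{i\xi h}\,dh=O(T^{-A}).$$

*Proof:* Let $W\in C_c^\infty(1,2)$ and

$$\Psi(x,x')=W(x/X)\,T\phi\big(T(x'-x)\big).$$

Since $\eta>\theta$ and $\phi(0)=0$, the function $\Psi$ vanishes at every point $(x_m,x_n)$ once $X$ is large. Thus $\langle\bar\mu\otimes\mu,\Psi\rangle=0$.

Fix a large $A'$. In Proposition 1.2.3 take $N>l$ so large that $\rho_N=O(x^{-A'-B-\eta-1})$. Replacing $\mu$ by $\mu-\rho_N$ changes the pairing by $O(X^{-A'})$. We have

$$\mu-\rho_N=\sum_{\xi\in\Xi\cup\{0\}}A_\xi(x)e^{i\xi x},\qquad A_0=P,\quad A_\xi(x)=b_\xi\sum_{j<N}c_j(i\xi x)^{-j}\ \ (\xi\ne0).$$

With $h=x'-x$, it follows that $\sum I_{\xi,\xi'}=O(X^{-A'})$, where

$$I_{\xi,\xi'}=\iint W(x/X)\,T\phi(Th)\,\overline{A_\xi(x)}\,A_{\xi'}(x+h)\,e^{i(\xi'-\xi)x}e^{i\xi'h}\,dx\,dh .$$

On the support, a derivative of the amplitude in $x$ costs a factor $O(1/X)$ and a derivative in $h$ costs $O(T)$. Integrating by parts, we get $I_{\xi,\xi'}\ll_L|b_\xi b_{\xi'}|X^{2B+1}\Pi(\xi,\xi')^{-L}$. By Lemma 2.1.1,

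$$\sum_{\xi\in\Xi\cup\{0\}}I_{\xi,\xi}=O(X^{-A'}).\tag{2.1.3}$$

In these diagonal terms, replace $A_\xi(x+h)$ by its Taylor polynomial in $h$ of degree $N-1$. For $\xi=0$ the error is $O(X^{2B+1-N})$. For $\xi\ne0$ the remainder and its $h$-derivatives are $O(|b_\xi|X^{-N})$. Integrating by parts in $h$ and summing over $\xi$ bounds the total error by $O(X^{1-N}T^{2B})$. Both errors are $O(X^{-A'})$ for large $N$.

After this replacement, $\overline{A_\xi(x)}A_\xi(x+h)$ is a power-log sum in $x$. Its coefficient of $x^{-l}$ is $p_l(h)$ for $\xi=0$, and $|b_\xi|^2(i\xi)^{-l}Q_l(i\xi h)$ for $\xi\ne0$.

It remains to isolate this coefficient. All the sums which occur lie in one finite-dimensional dilation-invariant space $V$ spanned by monomials $x^\alpha\log^kx$. We may assume that $x^{-l}\in V$. These monomials are linearly independent on $(1,2)$, so there are functions $W_{\alpha,k}\in C_c^\infty(1,2)$ dual to them. Put

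$$W_X=X^{l-1}\sum_k(-\log X)^k\,W_{-l,k}.$$

Then $\int W_X(x/X)f(x)\,dx=[x^{-l}]f$ for all $f\in V$. Apply (2.1.3) to each $W_{-l,k}$ and form this linear combination. We obtain the required identity with error $O(X^{l-A'})$, and $A'$ is arbitrary. ∎

### 2.2 The sum rule

**A. Mean square of the coefficients.**

**Proposition 2.2.1.** *We have $\sum_{T\le|\xi|\le2T}|b_\xi|^2\ll T$. So the series*

$$Z_m=\sum_{\xi\in\Xi}|b_\xi|^2(i\xi)^{-m}$$

*converges absolutely for $m\ge2$, and $(-1)^nZ_{2n}>0$ for $n\geq1$.*

*Proof:* Write $\hat\phi(t)=\int\phi(h)e^{ith}dh$. Choose $\phi_0\in C_c^\infty(\mathbb R)$ such that $\hat\phi_0\ge0$, $\hat\phi_0>0$ on $1\le|t|\le2$, and $\hat\phi_0$ vanishes at $0$ to order greater than $\deg p_0$. For example, take $\hat\phi_0=t^{2k}|\hat g|^2$, where $k$ is large and $g$ is a narrow bump function. Put

$$M(T)=T^{-1}\sum_\xi|b_\xi|^2\,\hat\phi_0(\xi/T).$$

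Apply Proposition 2.1.2 with $l=0$ and $\phi(h)=\phi_0(h)-\phi_0(h/2)$. The term with $p_0$ vanishes, and $Q_0=1$. We get $M(T)-M(T/2)=O(T^{-A})$. So $M(T)$ is bounded. ∎

**B. The identity.** For $m\ge2$ consider the following power series in $v$:

$$\begin{gathered}C_m(v)=\sum_{j+j'\ge m}(-1)^{j'}c_j\bar c_{j'}\,(1+v)^{-j}\frac{v^{j+j'-m}}{(j+j'-m)!},\\ K_m(v)=[x^{-m}]\Big(\overline{P(x)}\,P\big((1+v)x\big)\Big).\end{gathered}\tag{2.2.2}$$

The first depends only on the gamma factor. The second depends only on the poles of $F$, and it vanishes for large $m$.

**Proposition 2.2.3 (Sum rule).** *For every $m\ge2$ we have $Z_m\,C_m(v)+K_m(v)=0$.*

*Proof:* Fix $k\ge0$ and put $l=m+k$. Choose $\phi\in C_c^\infty(1,2)$ with $\int\phi(h)h^{k'}dh=\delta_{kk'}$ for $0\le k'\le k$. Let $q_k$ be the coefficient of $z^k$ in $Q_l(z)e^z$. The Schwartz function

$$g(t)=\int\phi(h)Q_l(ith)e^{ith}dh$$

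satisfies $g(t)=q_k(it)^k+O(|t|^{k+1})$ near $0$. Hence $|g(t)|\ll|t|^k$ on $\mathbb R$.

Multiply the identity of Proposition 2.1.2 by $T^k$ and let $T\to\infty$. The first term tends to the coefficient of $h^k$ in $p_{m+k}$. By Taylor's formula this is the coefficient of $v^k$ in $K_m$. The second term equals $\sum|b_\xi|^2(i\xi)^{-m-k}T^kg(\xi/T)$. By Proposition 2.2.1 and dominated convergence it tends to $q_kZ_m$. Finally,

$$q_k=\sum_{j+j'+k'=m+k,\ k'\le k}(-1)^{j'}c_j\bar c_{j'}\binom{-j}{k'}\frac1{(k-k')!}.$$

Here $k-k'=j+j'-m$, so $q_k$ is the coefficient of $v^k$ in $C_m$. ∎

### 2.3 The Stirling series: proof of Proposition 1.2.8 under (G)

By the sum rule, $C_m=0$ for all large even $m$. We first show that this forces the Stirling series to terminate. Then we apply the sum rule to its last term.

**A. Reformulation in terms of $\mathsf E$.**

**Lemma 2.3.1.** *If $C_m=0$, then $(s)_{m-1}\,\mathsf E(s)/\mathsf E(s+m-1)$ is a polynomial.*

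*Proof:* By (1.2.2) this series equals

$$(s)_{m-1}\,\mathsf E(s)\,\bar{\mathsf E}(2-m-s)=\sum_{j,j'}(-1)^{j'}c_j\bar c_{j'}\,\frac{\Gamma(s+m-1-j')}{\Gamma(s+j)}.$$

The terms with $j+j'<m$ are polynomials.

Let $\mathcal L:\mathbb C[[v]]\to\mathbb C[[1/s]]$ be the continuous linear map which sends the Taylor series of $g$ to the asymptotic series of $\int_0^1g(v)(1+v)^{-s}dv$. The beta integral gives

$$\mathcal L\big((1+v)^{-j}v^k/k!\big)=\Gamma(s+j-k-1)/\Gamma(s+j).$$

So the terms with $j+j'\ge m$ add up to $\mathcal L(C_m)=0$. ∎

**B. Termination.**

**Lemma 2.3.2.** *Suppose that $R_n(s)=(s)_n\,\mathsf E(s)/\mathsf E(s+n)$ is a polynomial for all large odd $n$. Then only finitely many $c_j$ are nonzero.*

*Proof:* Put $R=R_1$, so that $R_n(s)=R(s)R(s+1)\cdots R(s+n-1)$. The quotient $R_{n+2}/R_n$ shows that $R(s)R(s+1)$ is a rational function. As $R_n$ is rational for some odd $n$, the series $R$ is rational too. Note that $R(s)=s\,(1+O(s^{-2}))$.

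For $z\in\mathbb C$ put

$$e^+(z)=\sum_{k\ge0}\operatorname{ord}_{z+k}R,\qquad e^-(z)=\sum_{k<0}\operatorname{ord}_{z+k}R.$$

For large $n$ these are the orders of $R_n$ at $z$ and at $z-n$. So they are nonnegative. Their sum depends only on the class of $z$ modulo $\mathbb Z$, and its total over all classes is $\deg R=1$. Thus $e^+=0$ outside a single class. Since $\operatorname{ord}_zR=e^+(z)-e^+(z+1)$, all zeros and poles of $R$ lie in that class. The sum of the zeros minus the sum of the poles is $0$, so the class is $\mathbb Z$.

On $\mathbb Z$ the function $e^+$ takes the values $0$ and $1$. It equals $1$ far to the left and $0$ far to the right. Put

$$E_0(s)=\prod_{z\le0}(s-z)^{e^+(z)-1}\prod_{z>0}(s-z)^{e^+(z)},\qquad z\in\mathbb Z .$$

This is a finite product. Comparing divisors and leading coefficients gives $R(s)=sE_0(s)/E_0(s+1)$. So $\mathsf E/E_0$ is a Laurent series in $1/s$ invariant under $s\mapsto s+1$, and hence is constant.

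Therefore $\mathsf E$ is a rational function, bounded at infinity, whose poles are simple and lie in $\{0,-1,-2,\dots\}$. Such a function is a finite linear combination of the $1/(s)_j$. ∎

**C. Positivity.** Let $n$ be the last index with $c_n\ne0$, and suppose that $n\ge1$. Then $C_{2n}(v)=(-1)^n|c_n|^2(1+v)^{-n}$.

The series $K_{2n}$ is a power-log sum in $1+v$. Its coefficient of $(1+v)^{-n}$ is $\big|[x^{-n}]P\big|^2$. Distinct functions $(1+v)^\alpha\log^k(1+v)$ have linearly independent Taylor series. So the sum rule for $m=2n$ gives

$$|c_n|^2\sum_{\xi\in\Xi}|b_\xi|^2\xi^{-2n}+\big|[x^{-n}]P\big|^2=0,$$

which is impossible. Thus $\mathsf E=1$. ∎

### 2.4 Decaying exponentials: proof of Proposition 1.2.9 under (G)

Exponentially small terms of the kernel do not affect the sum rule. To detect them we use a test function whose support reaches the origin.

**A. The test function.** Choose a monic polynomial $p$, of some degree $e$, with $p(x\frac d{dx})P=0$. Then $p(x\frac d{dx})e^{-\lambda x}=U(\lambda x)e^{-\lambda x}$, where $U$ is a polynomial with leading term $(-z)^e$. By (1.2.7), on $(0,\infty)$,

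$$\mu_p:=p\Big(x\frac d{dx}\Big)\mu=\sum_\zeta\omega_\zeta v_\zeta,\qquad v_\zeta(x)=\sum_nb_nU(\bar\zeta y_nx)e^{-\bar\zeta y_nx}.$$

The distribution $\mu_p$ is supported on $\{x_n\}$. The series $v:=v_i$ defines a distribution on all of $\mathbb R$, and $v_{-i}(x)=v(-x)$.

Fix an integer $k$ which is large in terms of $B$ and $e$. Choose even functions $\phi,W\in C_c^\infty(\mathbb R)$ such that:

- $\phi=0$ near $0$, and $\int\phi=1$;
- $W=1$ near $0$, and $\int W(t)t^ldt=0$ for $0\le l\le2k+2e$.

Put

$$\Psi(x,x')=(xx')^k\,W\Big(\frac{x+x'}{2X}\Big)\,T\phi\big(T(x'-x)\big),\qquad\Psi_+=\Psi\cdot\mathbf 1_{x,x'>0}.$$

For large $X$ the function $\Psi_+$ vanishes near every point $(x_m,x_n)$. Therefore

$$\sum_{\zeta,\zeta'}\omega_\zeta\overline{\omega_{\zeta'}}\,\big\langle\overline{v_{\zeta'}}\otimes v_\zeta,\Psi_+\big\rangle=\big\langle\overline{\mu_p}\otimes\mu_p,\Psi_+\big\rangle=0 .\tag{2.4.1}$$

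The termwise pairing with $\Psi_+$ is legitimate. Indeed, $\Psi_+$ is a limit in $C^{k-1}(\mathbb R^2)$ of test functions supported in the open quadrant. For large $k$, integration by parts shows that the double series converge uniformly on such an approximating sequence.

Call $(\zeta,\zeta')=(i,i)$ and $(-i,-i)$ the *resonant* pairs.

**B. The resonant pairs.**

**Lemma 2.4.2.** *The total contribution of the resonant pairs to (2.4.1) tends to $0$ as $X\to\infty$.*

*Proof:* We have $|\omega_i|=|\omega_{-i}|$ and $\Psi(-x,-x')=\Psi(x,x')$. So this contribution equals $|\omega_i|^2\langle\bar v\otimes v,\Psi\cdot\mathbf 1_{xx'>0}\rangle$.

The function $\Psi\cdot\mathbf 1_{xx'<0}$ is supported in $|x|,|x'|\ll1/T$. For $L<k$ its $C^L$-norm is $O(T^{1+L-2k})$. Near the origin $\bar v\otimes v$ has finite order independent of $k$. So we may replace $\Psi\cdot\mathbf 1_{xx'>0}$ by $\Psi$.

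Use the coordinates $t=(x+x')/2$ and $h=x'-x$. The $(n,m)$th term of $\langle\bar v\otimes v,\Psi\rangle$ is $b_n\bar b_m$ times the integral of

$$W(t/X)\,T\phi(Th)\,e^{i(y_n-y_m)t}e^{i(y_n+y_m)h/2}$$

against a polynomial in $t,h,y_n,y_m$ of degree at most $2k+2e$ in $t$. For $n=m$ it vanishes by the moment conditions on $W$. The sum over $n\ne m$ is $O(X^{-1})$ by integration by parts and Lemma 2.1.1. ∎

**C. The other pairs.** For $\zeta=e^{i\vartheta}$ and $\zeta'=e^{i\vartheta'}$ put $\varrho=\bar\zeta y_n+\zeta'y_m$. Then $\operatorname{Re}\varrho\ge0$ and

$$|\varrho|^2=(y_n-y_m)^2+4y_ny_m\cos^2\frac{\vartheta+\vartheta'}2 .\tag{2.4.3}$$

For non-resonant pairs this gives $|\varrho|\gg y_n+y_m$. Put

$$L_k=\int_0^\infty x^{2k}\,U(\bar\zeta y_nx)\,\bar U(\zeta'y_mx)\,e^{-\varrho x}dx,$$

evaluated by the rule $\int_0^\infty x^le^{-\varrho x}dx=l!\,\varrho^{-l-1}$. This is a function of $\zeta,\zeta',n,m$.

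**Lemma 2.4.4.** *For all large $k$,*

$$\sum_{(\zeta,\zeta')\ \text{non-resonant}}\ \sum_{n,m}\omega_\zeta\overline{\omega_{\zeta'}}\,b_n\bar b_m\,L_k=0 .$$

*Proof:* Consider the $(n,m)$th term of $\langle\overline{v_{\zeta'}}\otimes v_\zeta,\Psi_+\rangle$, and in it the region $h=x'-x>0$. The region $h<0$ is symmetric. The factor $e^{-\bar\zeta y_nh}$ has modulus at most $1$.

For fixed $h$, the integral over $x>0$ is a linear combination, with coefficients $O((y_n+y_m)^{2e})$, of the integrals

$$\int_0^\infty x^l\,W\Big(\frac{x+h/2}X\Big)e^{-\varrho x}dx=l!\,\varrho^{-l-1}\big(1+O(1/X)\big),\qquad k\le l\le2k+2e .$$

This evaluation follows from $l+2$ integrations by parts, since $W=1$ near $0$.

So the $(n,m)$th term is $O(|b_nb_m|(y_n+y_m)^{2e-k-1})$, uniformly in $X$. It tends to $b_n\bar b_mL_k$ as $X\to\infty$. The lemma now follows from (2.4.1), Lemma 2.4.2 and dominated convergence. ∎

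**D. End of the proof.** Suppose that $\omega_\zeta\ne0$ for some $\zeta\ne\pm i$. Let $\zeta_1=e^{i\vartheta_1}$ be such a point with $\vartheta_1$ maximal. By Proposition 1.2.6 we have $0\le\vartheta_1<\pi/2$. Uniformly over the terms of Lemma 2.4.4,

$$L_k=(2k+2e)!\,\varrho^{-2k-1}\Big(\big(\bar\zeta\zeta'y_ny_m/\varrho^2\big)^e+O(1/k)\Big).$$

By (2.4.3), the least value $\varrho_0$ of $|\varrho|$ among the nonzero terms is attained exactly when $n=m=1$ and $(\vartheta,\vartheta')$ is one of

$$(\tfrac\pi2,\vartheta_1),\quad(-\vartheta_1,-\tfrac\pi2),\quad(\vartheta_1,\tfrac\pi2),\quad(-\tfrac\pi2,-\vartheta_1).$$

Put $\psi=\pi/4-\vartheta_1/2$ and $w=\omega_i\overline{\omega_{\zeta_1}}\ne0$. The first two pairs have $\varrho=\varrho_0e^{-i\psi}$ and $\omega_\zeta\overline{\omega_{\zeta'}}=w$. The last two have the conjugate values. In all four cases $\bar\zeta\zeta'y_1^2/\varrho^2=y_1^2/\varrho_0^2$.

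Divide the identity of Lemma 2.4.4 by $(2k+2e)!\,\varrho_0^{-2k-1}$ and let $k\to\infty$. All other terms disappear by dominated convergence, and we find

$$\operatorname{Re}\big(w\,e^{i(2k+1)\psi}\big)\longrightarrow0 .$$

This is impossible, since $0<2\psi\le\pi/2$. Proposition 1.2.9 is proved under (G). ∎

## 3 Exponents of bounded density

Here we assume that $(x_n)$ has a bounded number of terms in unit intervals. No spacing condition is imposed on $(y_n)$.

### 3.1 Limits of translates

**A. The class $\mathcal K$.** Say that a distribution $v$ on $(1,\infty)$, or on $\mathbb R$, belongs to $\mathcal K$ if there is $M$ with the following property. On every open unit interval of its domain, $v$ is annihilated by multiplication by some nonzero polynomial of degree at most $M$.

Thus $\mu\in\mathcal K$. The class is closed under sums and under multiplication by smooth functions. Its elements have locally finite support, so a continuous function in $\mathcal K$ is zero.

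Suppose that $v\in\mathcal K$, that $t_k\to\infty$, and that $\varepsilon_k\,v(\cdot+t_k)\to w$ as distributions for some scalars $\varepsilon_k$. Then $w\in\mathcal K$. To see this on a given unit interval, normalize the annihilating polynomials and pass to a convergent subsequence.

The translates of each $u_j$ form a bounded set of distributions. By Dirichlet's approximation theorem there is a sequence $t_k^*\to\infty$ with $e^{i\xi t_k^*}\to1$ for every $\xi\in\Xi$. For this sequence $u_j(\cdot+t_k^*)\to u_j$.

**B. The terms of the summation formula.**

**Proposition 3.1.1.** *There are constants $\kappa_j$ such that $w_j=c_ju_j+\kappa_j\in\mathcal K$ for all $j\ge0$.*

*Proof:* Suppose that $\kappa_j$ has been found for $j<J$. Then

$$v=x^J\Big(\mu-\sum_{j<J}x^{-j}w_j\Big)\in\mathcal K.$$

By Proposition 1.2.3 we have $v=P_J+c_Ju_J+v_1$. Here $P_J$ is a power-log sum, and $v_1(\cdot+t)\to0$ as $t\to\infty$.

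If $P_J\neq0$, then $P_J(x)=x^a(\log x)^b\big(g(\log x)+o(1)\big)$ at infinity, where $a$ is real and $g$ is a nonzero trigonometric polynomial. Suppose that $P_J$ is unbounded at infinity. Choose $t_k\to\infty$ with $|g(\log t_k)|$ bounded below. Then $v(\cdot+t_k)/P_J(t_k)\to1$, which is impossible since $1\notin\mathcal K$.

So $P_J$ is bounded at infinity, and therefore $P_J'\to0$. Along a subsequence, $P_J(t_k^*)$ tends to some $\kappa_J$. Then $v(\cdot+t_k^*)\to c_Ju_J+\kappa_J$, and this limit lies in $\mathcal K$. ∎

### 3.2 Proof of Propositions 1.2.8 and 1.2.9 under (B)

**A. The Stirling series.** For large $j$ the function $w_j$ is continuous, so it vanishes. As $u_j$ is not constant, $c_j=0$. Let $n$ be the last index with $c_n\ne0$.

By Proposition 1.2.3, the difference $\mu-\sum_{j\le n}x^{-j}w_j$ is continuous on $(1,\infty)$. It lies in $\mathcal K$, so it is zero. For $j<n$ the difference $w_j-(c_j/c_n)w_n^{(n-j)}$ is a constant with locally finite support, so it is zero too. Hence

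$$\mu=\sum_{j\le n}\frac{c_j}{c_n}\,x^{-j}\,w_n^{(n-j)}\qquad\text{on }(1,\infty).$$

Since $w_n\ne0$ and $w_n(\cdot+t_k^*)\to w_n$, the support of $w_n$ contains a point of $(1,\infty)$. If $w_n$ has exact order $o$ at that point, then $\mu$ has exact order $o+n$ there, because $c_0=1$. But $\mu$ is a measure. So $n=0$ and $\mathsf E=1$. ∎

**B. The decaying exponentials.** We have shown that $\mu=u_0+\kappa_0$ on $(1,\infty)$. Comparing with (1.2.7) gives

$$\kappa_0-P(x)=\sum_{\zeta\ne\pm i}\omega_\zeta\sum_nb_ne^{-\bar\zeta y_nx},\qquad x>1.$$

The left side is a power-log sum and the right side decays exponentially. So both vanish.

The exponents $\bar\zeta y_n$ are distinct, and only finitely many of them have real part below any given bound. If the right side had a nonzero term, the terms with the least real part could not cancel. Thus $\omega_\zeta=0$ for $\zeta\ne\pm i$. ∎

This finishes the proof of Theorem 1.1.4.

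## 4 Applications

### 4.1 Riemann's equation and equations of small degree

**A. The admissible values of $\delta$.** Replacing $s$ by $s+\frac{\delta-1}2$ turns (0.1) into (1.1.1) with $\gamma(s)=\pi^{-s/2}\Gamma\big(\frac s2+\frac{\delta-1}4\big)$. So Definitions 1.1.2 and 1.1.3 apply to (0.1).

**Theorem 4.1.1.** *Let $\delta\in\mathbb R$. Equation (0.1) has a sparse solution if and only if $\delta=1$ or $\delta=3$.*

*Proof:* In this case

$$Y(s)=\Gamma\Big(\frac{1+\delta}4-\frac s2\Big)\,\Gamma\Big(\frac{5-\delta}4-\frac s2\Big).$$

If there is a sparse solution, then $E\equiv1$ by Propositions 1.2.8 and 1.2.6. So the poles of $Y$ are exactly the positive integers. This means that $\{\frac{1+\delta}2,\frac{5-\delta}2\}=\{1,2\}$. The converse follows from (1.1.5). ∎

We recall Riemann's Mellin transform argument in the form needed below. Suppose that

$$a_0+\sum_{n\geq1} a_ne^{-\pi x_n^2t}=t^{-\delta/2}\Big(b_0+\sum_{n\geq1} b_ne^{-\pi y_n^2/t}\Big),\qquad t>0,\tag{4.1.2}$$

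where $\sum|a_n|x_n^{-B}$ and $\sum|b_n|y_n^{-B}$ converge for some $B$. Then $\varphi=\sum_{n\ge1}a_nx_n^{-s}$ and $\psi=\sum_{n\ge1}b_ny_n^{-s}$ either both vanish or form a solution of (0.1).

**Example 4.1.3.** The function $\Theta(\tau)=\sum_{n\in\mathbb Z}e^{\pi in^2\tau}$ has no zeros in the upper half-plane and is $O(1+(\operatorname{Im}\tau)^{-1/2})$ there. So for every $\delta>0$ the power $\Theta^\delta$ has Fourier coefficients of polynomial growth. It gives a relation (4.1.2) with exponents among the $\sqrt n$, whose gaps satisfy the inequalities in (G) with $\theta=\theta'=1$. Thus the condition $\theta\theta'<1$ cannot be weakened to $\theta\theta'\le1$.

**B. Separated exponents in degree less than 2.**

**Corollary 4.1.4.** *Let $1\le d<2$. Equation (1.1.1) has a solution with $\lambda_{n+1}-\lambda_n\gg1$ and $\lambda'_{n+1}-\lambda'_n\gg1$ if and only if $\chi$ has the form given in Theorem 1.1.4.*

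*Proof:* Such a solution satisfies (G) with $\theta=\theta'=d-1$. Conversely, the solutions in §1.1B have exponents among constant multiples of the $n^d$. ∎

The statement fails for $d=2$, by Example 4.1.3. For integer exponents, [KP4] also excludes the two remaining equations when $1<d<2$. For separated exponents they do occur, as $\zeta\big(ds-\frac{d-1}2\big)$ shows.

### 4.2 Spheres and automorphic forms

**A. Summation formulas on spheres.**

**Corollary 4.2.1.** *Let $n\ne1,3$. Let $m$ be a complex measure on $\mathbb R^n$ whose Fourier transform $\hat m$ is a measure, and suppose that $|m|$ and $|\hat m|$ have polynomial growth. Suppose that, apart from the origin, $m$ is carried by the spheres $|x|=x_j$ and $\hat m$ by the spheres $|x|=y_j$, where the radii satisfy (G) or (B). Then $m=0$.*

*Proof:* Let $H$ be a homogeneous harmonic polynomial of degree $\ell$. The Fourier transform of $H(x)e^{-\pi t|x|^2}$ is $i^{-\ell}t^{-n/2-\ell}H(x)e^{-\pi|x|^2/t}$. Pairing with $m$ gives (4.1.2) with $\delta=n+2\ell\notin\{1,3\}$ and $a_j=\int_{|x|=x_j}H\,dm$.

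By Theorem 4.1.1 these integrals vanish for all $H$ and all $j\geq1$. So $m$ is a multiple of the Dirac measure at the origin. Then $\hat m$ is a multiple of Lebesgue measure, and so it is zero. ∎

**B. A gap theorem.**

**Corollary 4.2.2.** *Let $f(\tau)=a_0+\sum_{n\ge1}a_ne^{2\pi i\lambda_n\tau}$ be nonconstant, with $\lambda_n>0$, coefficients of polynomial growth in $\lambda_n$, and $\lambda_{n+1}-\lambda_n\gg\lambda_n^\varepsilon$ for some $\varepsilon>0$. Suppose that*

$$f\Big(\frac{a\tau+b}{c\tau+d}\Big)=C\,(c\tau+d)^kf(\tau)$$

*for some real $k$, some $C\ne0$ and one matrix $\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\mathrm{SL}(2,\mathbb R)$ with $c\ne0$. Then $k=1/2$ or $k=3/2$.*

*Proof:* The matrix sends $\tau=-d/c+it/|c|$ to $a/c+i/(|c|t)$. So the hypothesis gives (4.1.2) with $\delta=2k$ and $x_n=y_n=(2\lambda_n/|c|)^{1/2}$. These exponents satisfy (G) with $\theta=\theta'=\max(1-2\varepsilon,0)$. Apply Theorem 4.1.1. ∎
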